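\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Comm}{Comm}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\tow}{\operatorname{tower}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{A gap theorem for Dehn functions of one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dehn function of a one-relator group is either at most doubly exponential in a power of $n$, or at least a tower of exponentials of height proportional to $\log n$. Both bounds are attained. In particular, no one-relator group has a triply exponential Dehn function.

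The gap comes from a structure theorem for the way in which non-unimodular Baumslag--Solitar relations can be combined in a one-relator group. One consequence is that, for each element $g$ of infinite order, the ratios $|n/m|$ with $g^m$ conjugate to $g^n$ form a cyclic group. The proof rests on the one-relator pushout inequality of Louder and Wilton.
\end{abstract}

\section{Introduction}

\subsection{Dehn functions of one-relator groups}

Magnus' algorithm decides whether a word is a consequence of a single relator, but says little about how many applications of the relator may be needed. That number is measured by the Dehn function, and on one-relator groups it varies wildly. Write $E_0(n)=n$, $E_{k+1}(n)=2^{E_k(n)}$ and $\tow(x)=E_{\lfloor x\rfloor}(1)$. Besides linear and quadratic functions, one finds non-integral powers of $n$ \cite{GW}, and the function $E_1$ for the Baumslag--Solitar group $BS(1,2)$. The Baumslag--Gersten group
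\[
\langle a,t\mid (tat^{-1})a(tat^{-1})^{-1}=a^2\rangle
\]
has Dehn function $\tow(\log_2 n)$ \cite{Gersten,Platonov}. Bernasconi gave a general upper bound of Ackermann type \cite{Bernasconi}.

The bottom of this range is now understood. Louder and Wilton showed that all the Baumslag--Solitar subgroups of a one-relator group are conjugate into one two-generator subgroup \cite{LW}. Linton reduced Gersten's hyperbolicity conjecture to an explicit family of groups \cite{Linton}, and the conjecture was proved in \cite{OAI}. Kharlampovich and Miasnikov then showed that every torsion-free one-relator group is hyperbolic relative to subgroups assembled from generalized Baumslag--Solitar groups \cite{KM1,KM2}.

This last description leaves room for a great many Dehn functions. For instance, Gersten's groups
\[
\Gamma_k=\langle x_0,\dots,x_k\mid x_ix_{i-1}x_i^{-1}=x_{i-1}^2,\ 1\le i\le k\rangle
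\]
are assembled in this way, have deficiency one, and have Dehn function $E_k$ \cite{Gersten}. Our main theorem says that one-relator groups skip almost all of this range.

\begin{theorem}[Gap theorem]\label{thm:gap}
Let $\delta$ be the Dehn function of a finite one-relator presentation. There is a constant $c>0$ such that one of the following holds.
\begin{enumerate}[(i)]
\item $\delta(n)\le 2^{2^{n^c}}$ for all large $n$.
\item $\delta(n)\ge \tow(c\log n)$ for all large $n$.
\end{enumerate}
\end{theorem}

The Baumslag--Gersten group shows that (ii) is sharp up to the constant, and the next example does the same for (i).

\begin{example}
The group $\Gamma_2=\langle z,y,s\mid yzy^{-1}=z^2,\ sys^{-1}=y^2\rangle$ is a one-relator group. Indeed, the first relation gives $z^{-1}yz=zy$. If $t=z^{-1}s^{-1}$, then the second becomes $ty^2t^{-1}=zy$, and this eliminates $z$. By Theorem \ref{thm:gap}, for $k\ge3$ the group $\Gamma_k$ is not even quasi-isometric to a one-relator group.
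\end{example}

\subsection{The cluster theorem}

In $\Gamma_k$, the stable letter of each Baumslag--Solitar relation is distorted by the next relation. To prove Theorem \ref{thm:gap} we must control all chains of this kind, including those whose consecutive relations are linked only indirectly.

Let $G$ be a torsion-free group. Non-trivial elements $g,h$ are \emph{commensurable} if $g^m=h^n$ for some $m,n\neq0$. The \emph{class} $[g]$ consists of all conjugates of elements commensurable with $g$. The \emph{commensurator} $\Comm(g)$ is the subgroup of elements $s$ such that $sg^ms^{-1}=g^n$ for some $m,n\ne0$, and
\[
\Delta_g\colon\Comm(g)\to\QQ_{>0},\qquad \Delta_g(s)=|n/m|,
\]
is a homomorphism. We call $s$ a \emph{stable letter} of $g$ if $\Delta_g(s)\neq1$. If $g$ has a stable letter, then $g$ and $[g]$ are \emph{unbalanced}.

\begin{definition}
The graph $\cN(G)$ has a node for each class, and a further node $\partial g$ for each unbalanced class $[g]$. Distinct classes are adjacent if they have commuting representatives, and $[s]$ is adjacent to $\partial g$ whenever $s$ is a stable letter of $g$.

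A \emph{cluster} is a component of $\cN(G)$. Its \emph{elements} are the elements of its classes, and it is \emph{unbalanced} if one of them is. The \emph{arrow} of an unbalanced class $[g]$ runs from the cluster of $[g]$ to the cluster of $\partial g$.
\end{definition}

An element $s$ is \emph{bare} if it has a power which is a stable letter of some $g$, and every element commensurated by a non-trivial power of $s$ is commensurable with $s$ or with $g$. In particular, a bare element lies in no copy of $\ZZ^2$.

\begin{theorem}[Cluster theorem]\label{thm:cluster}
Let $G$ be a finitely generated, torsion-free one-relator group.
\begin{enumerate}[(i)]
\item Each cluster contains at most one unbalanced class, and every $\Delta_g$ has cyclic image.
\item Every homomorphism $G\to\ZZ$ kills every element of an unbalanced cluster.
\item Suppose that an arrow runs from $\cC$ to $\cC'$, and that a different arrow ends at $\cC$. Then $\cC'$ is balanced, and all its elements are bare.
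\end{enumerate}
\end{theorem}

So the only directed cycles of arrows are loops, as in the Baumslag--Gersten group, and no other arrow leads into a loop. Every other directed path has at most two arrows, as in $\Gamma_2$.

One-relator groups with torsion are hyperbolic, so their elements of infinite order are balanced. Applying Theorem \ref{thm:cluster} to powers of the generators, we obtain the following.

\begin{corollary}
None of the groups
\begin{gather*}
\langle a,s,t\mid a^s=a^2,\ a^t=a^3\rangle,\qquad
\langle a,b,s,t\mid ab=ba,\ a^s=a^2,\ b^t=b^3\rangle,\\
\langle a,b,c,d\mid a^b=a^2,\ b^c=b^3,\ c^d=c^5\rangle
\end{gather*}
has a subgroup of finite index that embeds in a one-relator group.
\end{corollary}

The closest earlier work is \cite{KM2}. The graph $\cN(G)$ is a variant, taken modulo conjugacy, of the incidence graph introduced there. Theorem 21.1 of that paper restricts the non-unimodular pieces of a one-relator group by counting homomorphisms to $\QQ$.

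\subsection{Remarks about the theorems and their proofs}

Theorem \ref{thm:cluster} is proved by induction on the rank-two subgroups of the free group that contain the relator, in the spirit of Linton's towers \cite{Linton}. In a Magnus splitting, a new Baumslag--Solitar relation appears when a conjugacy class returns to itself after passing through the edge groups. The pushout inequality of \cite{LW} shows that the orbits of conjugacy classes can branch only at two elements, which together generate a subgroup containing the relator. A leading-term argument, the escape lemma of \S\ref{ss:escape}, then shows that one of these two elements never returns. For part (iii) we also use the work of Collins and Howie on intersections of Magnus subgroups \cite{Collins,Howie}.

To deduce Theorem \ref{thm:gap} we perform Britton reductions on words with large exponents, as was done for the Baumslag--Gersten group in \cite{Platonov,MUW}. The upper bound uses the structure theorems of the recent preprints \cite{KM1,KM2}, which are stated in \S\ref{ss:hierarchies}. Theorem \ref{thm:cluster} uses only one short result from them, \cite[Proposition 3.1]{KM1}. We do not determine which functions occur within either alternative of Theorem \ref{thm:gap}.

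\section{One-relator complexes and Magnus subgroups}

\subsection{$w$--subgroups}

Let $F$ be the fundamental group of a finite rose $\Omega$ with at least two petals. Let $w\in F$ be non-trivial, cyclically reduced and not a proper power. The group $G=F/\ncl w$ is torsion-free, and its presentation complex $X$ is aspherical. For these facts, and for the Freiheitssatz and Magnus splittings, see \cite{LS}. A \emph{free face} of a 2-complex is an edge crossed exactly once by the attaching maps.

The primitivity rank $\pi(w)$ is the least rank of a subgroup containing $w$ as an imprimitive element, and is $\infty$ if $w$ is primitive. Here $\pi(w)\geq 2$. We use the following results.

\begin{enumerate}[(A)]
\item If $\pi(w)>2$, then every two-generator subgroup of $G$ is free \cite[Theorem 1.5]{LW}.
\item If $\pi(w)=2$, then only finitely many rank-two subgroups contain $w$ imprimitively, and one of them, the \emph{$w$--subgroup} $K$, contains the others. It is maximal among the rank-two subgroups of $F$. The group $P=K/\ncl w$ embeds in $G$, and every non-free two-generator subgroup is conjugate into it \cite[Corollary 1.10 and \S6]{LW}. Moreover, $P$ is malnormal \cite[Proposition 3.1]{KM1}.
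\item Let $Y\to X$ be an immersion of a finite complex, not necessarily connected. Identifying all the 2-cells of $Y$ and folding produces the \emph{immersed one-relator pushout} $\hat Y$. If some petal crossed by $w$ has no free face of $Y$ above it, then $\chi(Y)\le\chi(\hat Y)$ \cite[Corollary 3.2]{LW}.
\item A combinatorial map from a finite complex to $X$ factors as a surjective, $\pi_1$-surjective map followed by an immersion \cite[Lemma 6.11]{LW}. A finite connected 2-complex whose fundamental group is a proper quotient of $F_2$ has $\chi\ge0$ \cite[Lemma 6.14]{LW}.
\end{enumerate}

\begin{lemma}\label{lem:reduce}
If $\pi(w)>2$, then $G$ has no unbalanced elements and $\cN(G)$ has no edges. If $\pi(w)=2$, then $\cN(G)$ is the disjoint union of $\cN(P)$ and a set of isolated balanced classes. In that case, a non-trivial element of $P$ has the same commensurator in $P$ as in $G$, and if it is bare in $P$ then it is bare in $G$.
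\end{lemma}

\begin{proof}
If $s\in\Comm(g)\smallsetminus1$ is not commensurable with $g$, then $\langle s,g\rangle$ is not free. So this cannot happen when $\pi(w)>2$, and when $\pi(w)=2$ the pair lies in a conjugate of $P$. The rest follows from malnormality.
\end{proof}

\subsection{Ports}

Fix a petal $e$ crossed by $w$, and let $A$ be the subgroup generated by the other petals. It embeds in $G$. For a complex $Y$ over $X$, let $Y_e$ be the 1-skeleton with the open edges above $e$ removed. For a subgroup $K\ni w$, let $X_K$ be the cover of $\Omega$ corresponding to $K$, with one 2-cell attached along the based lift of $w$.

We say that an immersion $Y\to X$ of a finite complex is \emph{$e$-closed} if no free face lies above $e$, and each component has a 2-cell and has non-negative Euler characteristic.

\begin{lemma}\label{lem:Ke}
There is a malnormal subgroup $K_e\le F$ of rank two, containing $w$, such that every $e$-closed immersion factors through $X_{K_e}$. If $\pi(w)=2$, then $K_e$ is the $w$--subgroup.
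\end{lemma}

\begin{proof}
If $Y$ is $e$-closed, then $\hat Y$ is connected, and its 1-skeleton represents a subgroup $K(Y)\ni w$. This has rank at most two by (C). Disjoint unions of $e$-closed immersions are $e$-closed, and $K(Y\sqcup Y')$ contains both $K(Y)$ and $K(Y')$. Subgroups of $F$ of bounded rank satisfy the ascending chain condition \cite{Takahasi}, so some $K(Y)$ contains all the others.

Enlarge this subgroup (or $\langle w\rangle$, if there is no such $Y$) to a subgroup $K_e$ which is maximal among those of rank at most two. If $K_e\cap gK_eg^{-1}\neq1$, then $\langle K_e,g\rangle$ is a proper free quotient of $F_3$, so $g\in K_e$. If $\pi(w)=2$, then the core graph of the $w$--subgroup, with its 2-cell, is $e$-closed. This gives the last assertion.
\end{proof}

Let $\Lambda$ be the core graph of $K_e$. It has an edge above $e$, so each component of $\Lambda_e$ contains at most one embedded circle. These circles are the \emph{$A$-ports}. We identify them with the conjugacy classes in $A$ that they represent, up to inversion. They are not proper powers, because $K_e$ is malnormal.

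\begin{remark}\label{rem:ports}
If $\Lambda$ is a theta graph, then there is at most one $A$-port. Otherwise $\Lambda$ has only two embedded circles. In either case, any two distinct embedded circles represent, up to conjugacy, the two elements of a basis of $K_e$.
\end{remark}

\begin{lemma}\label{lem:ports}
Let $c\in A$ be non-trivial and not a proper power in $A$.
\begin{enumerate}[(i)]
\item If $hc^mh^{-1}\in A$ for some $h\in G\smallsetminus A$ and $m\neq0$, then $c$ is an $A$-port.
\item If $c=g^m$ with $g\in G\smallsetminus A$, then $g$ is conjugate into the image of $K_e$.
\item If $\pi(w)=2$ and $c$ is conjugate in $G$ into $P$, then $c$ is an $A$-port.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction follows that of \cite[Theorem 6.17]{LW}. We first choose a complex over $X$. For (i), take loops in $X_e$ representing $c^m$ and $hc^mh^{-1}$, joined by a path representing $h$. For (ii), take a wedge of loops representing $c$ and $g$. For (iii), take $\Lambda$ with its 2-cell, joined to a loop representing $c$ by a path representing the conjugator.

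In each case the hypothesis says that a certain loop is a product of conjugates of $w^{\pm1}$. Attach a 2-cell on a stem for each factor, and fold to an immersion $Y\to X$ using (D). The loop becomes null-homotopic in $Y$. So $\pi_1Y$ is infinite cyclic in (i) and (ii), and is isomorphic to $P$ in (iii). Hence $\chi(Y)\ge0$. Collapse free faces above $e$ until none remain. This changes neither $Y_e$ nor the homotopy type.

Suppose that no 2-cell survives. Then $\pi_1Y$ is free, so we are in case (i) or (ii), and $Y$ is a graph with one embedded circle. The component of $Y_e$ containing this circle carries $\pi_1Y$ and contains all the given loops in $Y_e$. Therefore $h\in A$, or $g\in A$, contrary to the hypothesis. So $Y$ is $e$-closed and factors through $X_{K_e}$. This proves (ii). It also shows that a power of $c$ is conjugate in $F$ into $K_e$, and so is represented by an immersed loop in $\Lambda_e$. This proves (i) and (iii).
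\end{proof}

\section{The graph of a Magnus splitting}\label{sec:theta}

In this section and the next, $F$ has rank two and $w$ is imprimitive. Fix an epimorphism $\phi\colon G\to\ZZ$ and a basis $a,t$ of $F$ with $\phi(a)=0$ and $\phi(t)=1$. Put $a_i=t^iat^{-i}$. After conjugation, $w$ is a cyclically reduced word in $F_0=\langle a_0,\dots,a_N\rangle$ involving both $a_0$ and $a_N$, where $N\ge1$. Let
\[
H=F_0/\ncl w,\qquad A=\langle a_0,\dots,a_{N-1}\rangle,\qquad B=\langle a_1,\dots,a_N\rangle.
\]
Then $G$ is the HNN extension of $H$ in which $tct^{-1}=\sigma(c)$ for $c\in A$, where $\sigma(a_i)=a_{i+1}$. Applying the previous section to $H$, with $e=a_N$ and with $e=a_0$, we obtain $A$-ports and $B$-ports. There are two cases.
\begin{description}
\item[Case I.] The primitivity rank of $w$ in $F_0$ is two. We write $K\le F_0$ and $P\le H$ for the groups given by (B).
\item[Case II.] The primitivity rank of $w$ in $F_0$ is greater than two.
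\end{description}

\subsection{Orbits of conjugacy classes}

Define a directed graph $\Theta$ as follows. Its vertices are the classes of $H$. Its edges are the classes of $A$, and we name each edge by a representative $c$ which is not a proper power in $A$. The edge $c$ runs from $[c]$ to $[\sigma(c)]$.

Suppose that all the vertices of an embedded cycle are balanced in $H$. On each vertex there is a positive, conjugation-invariant function $\nu$ with $\nu(g^n)=|n|\nu(g)$, which is unique up to scale. The \emph{ratio} of the cycle is the product of the numbers $(\nu(\sigma c)/\nu(c))^{\pm1}$ over its edges, with signs given by the direction of travel.

\begin{lemma}\label{lem:theta}
The components of $\Theta$ correspond bijectively to the classes of $G$ that meet $H$. Let $g\in H\smallsetminus1$, let $\Theta_g$ be its component, and take $\Comm(g)$ in $G$.
\begin{enumerate}[(i)]
\item If $\Theta_g$ is a tree, then $\phi$ vanishes on $\Comm(g)$, and the image of $\Delta_g$ is generated by the corresponding images, computed in $H$, for the vertices of $\Theta_g$.
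\item If $\Theta_g$ has balanced vertices and just one embedded cycle, of ratio $q$, then $\Delta_g$ has image $q^{\ZZ}$. If moreover $q\neq1$, then $\phi$ vanishes on $\ker\Delta_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Britton's lemma, conjugation by $s\in G$ between two elements of $H$ is a sequence of conjugations in $H$ and applications of $\sigma^{\pm1}$. It traces a path in $\Theta$ of signed length $\phi(s)$. Conversely, every path arises in this way after passing to powers. If $s\in\Comm(g)$, then the path is closed, and $\Delta_g(s)$ is the product of the factors $(\nu(\sigma c)/\nu(c))^{\pm1}$ along it. So $\phi(s)$ and $\Delta_g(s)$ depend only on the homology class of the path, which gives (ii). For (i), make the same calculation modulo the subgroup generated by the images at the vertices; the functions $\nu$ are well defined modulo this subgroup.
\end{proof}

\begin{lemma}\label{lem:regular}
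If distinct edges $c,c'$ leave the same vertex, then both are $A$-ports. If they enter the same vertex, then $\sigma(c),\sigma(c')$ are $B$-ports. If $c$ enters and $c'$ leaves a vertex that contains no port, then $\sigma(c)$ is conjugate in $H$ to $c'^{\pm1}$.
\end{lemma}

\begin{proof}
The first two assertions follow from Lemma \ref{lem:ports}(i). In the third, the same lemma shows that $\sigma(c)$ and $c'$ generate their own commensurators in $H$, and these commensurators are conjugate.
\end{proof}

\subsection{The escape lemma}\label{ss:escape}

An edge of $\Theta$ is \emph{trapped} if it begins a directed path that repeats some edge.

\begin{lemma}[Escape lemma]\label{lem:escape}
If $w$ lies in the normal closure in $F_0$ of the edges $c_1,\dots,c_k$, then some $c_i$ is not trapped.
\end{lemma}

\begin{proof}
Suppose otherwise, and choose such a path for each $i$. Let $M$ be the normal closure in $F$ of $w$ and all the edges of these paths. Since $M\le\ker\phi$, the map $\phi$ is defined on the vertices of the Cayley graph of $F/M$. Each $x\in M$ traces a 1-cycle in this graph. Let $\tau(x)$ be the largest value of $\phi$ at the initial vertex of an edge with non-zero coefficient, and put $\tau(x)=-\infty$ if the cycle is zero. Then
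\[
\tau(x^n)=\tau(x)\ \ (n\neq0),\qquad \tau(gxg^{-1})=\tau(x)+\phi(g),\qquad \tau(xy)\le\max(\tau(x),\tau(y)),
\]
with equality in the last formula if $\tau(x)\neq\tau(y)$.

Call an edge $c$ of one of the paths \emph{high} if $\tau(c)$ is finite and at least $\tau(w)$. If $c'$ follows $c$, then an element $h\sigma(c)^mh^{-1}c'^{-n}$, with $h\in F_0$ and $mn\neq0$, lies in the normal closure of $w$ in $F_0$. As $\phi(F_0)=0$, the value of $\tau$ on this element is at most $\tau(w)$. It follows that
\begin{equation}\label{eq:climb}
\tau(c')=\tau(c)+1\qquad\text{if $c$ is high or if }\tau(w)=-\infty.
\end{equation}
So a path that begins with a high edge cannot repeat an edge, and it suffices to show that some $c_i$ is high.

If $\tau(w)$ is finite, this holds because $\tau(w)\le\max_i\tau(c_i)$. Suppose that $\tau(w)=-\infty$. The first homology of the Cayley graph is $M/[M,M]\neq0$, and it is spanned by translates of the cycles of the normal generators of $M$. So $\tau$ is finite on an edge of one of the paths. By \eqref{eq:climb} it is finite on the first edge of that path, which is therefore high.
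\end{proof}

\subsection{Cycles in Case I}

In Case I, call a vertex \emph{peripheral} if it meets $P$. The other vertices are balanced. All the ports are circles in the core graph of $K$, so by Remark \ref{rem:ports} there are at most two of them altogether, and if there are two then they form a basis of $K$. By Lemma \ref{lem:ports}(iii), every edge leaving a peripheral vertex is an $A$-port, and $\sigma$ sends every edge entering one to a $B$-port.

A \emph{bridge} is a non-trivial directed path whose end vertices are peripheral and whose interior vertices are not. Its end vertices may coincide, in which case it is \emph{closed}. It begins with an $A$-port $p$ and ends with a $B$-port $p'$. We call an element of a group \emph{essential} if it survives under some homomorphism to $\ZZ$.

\begin{proposition}\label{prop:bridge}
In Case I there is at most one bridge. If it exists, then $p$ or $p'$ is essential in $P$. Every embedded cycle other than a closed bridge is a whole component of $\Theta$, has no peripheral vertex, and has ratio one. If $p=p'$, then the bridge also has ratio one.
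\end{proposition}

\begin{proof}
By Lemma \ref{lem:regular}, an embedded path with no peripheral interior vertices is directed, and a bridge is determined by its first edge. If there were two bridges, then both ports would begin bridges, and each bridge would end at a vertex where a bridge begins. Both ports would then be trapped. They form a basis of $K\ni w$, so this contradicts the escape lemma. The assertions about cycles now follow from Lemma \ref{lem:regular}.

The group $P$ has a non-trivial homomorphism to $\ZZ$. If $p\neq p'$, then it cannot kill both. Suppose that $p=p'$ and that it kills $p$. Extend $p$ to a basis of $K$. Then $w$ has exponent sum zero in the other basis element, so $w$ lies in the normal closure of $p$ in $K$. But $p$ is trapped, which contradicts the escape lemma again.
\end{proof}

\subsection{Cycles in Case II}

\begin{proposition}\label{prop:caseII}
In Case II, each component of $\Theta$ has at most one embedded cycle. If $a$ is unbalanced in $G$, then $[a]$ is the only unbalanced class of $G$.
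\end{proposition}

\begin{proof}
Suppose that some finite subgraph has more edges than vertices. There are at most two $A$-ports, so by Lemma \ref{lem:regular} at most one vertex has more than one outgoing edge, and that vertex has two. Hence every vertex of the subgraph has an outgoing edge in the subgraph, and the subgraph contains two $A$-ports. Both are trapped, which contradicts Remark \ref{rem:ports} and the escape lemma.

For the second assertion, note that an unbalanced element has translation length zero on the Bass--Serre tree, so is conjugate into $H$. Since $w$ is primitive in $K_{a_N}$ and in $K_{a_0}$, these subgroups have cyclic images in $H$. So the $A$-ports lie in a single vertex $z_A$, and the $B$-ports lie in a single vertex $z_B$. All vertices are balanced, and a cycle avoiding $z_A$ and $z_B$ has ratio one. Suppose that there are two unbalanced classes. Then there are exactly two, and $z_A$ and $z_B$ lie in different components, each on a cycle of ratio different from one.

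The component of $z_B$ contains no $A$-port, so its cycle is directed. Let $c_1,\dots,c_k$ be the edges of this cycle, starting at $z_B$. By Lemma \ref{lem:regular}, the element $d=\sigma(c_k)$ is a $B$-port. Identify the abelianization of $\ker(F\to\ZZ)$ with $\ZZ[t^{\pm1}]$ by $a_i\mapsto t^i$, and write $\bar x$ for the image of $x$. Choose a basis $y,w$ of $K_{a_0}$. As $d$ is conjugate in $F_0$ to a primitive element of this group,
\[
\bar d=n\bar y+j\bar w\qquad\text{with }\gcd(n,j)=1,
\]
and $d$ is conjugate in $H$ to $y^n$.

The element $c_1$ generates its commensurator in $H$, so $y$ is conjugate to a power $c_1^r$. The ratio of the cycle is $|nr|\neq1$. So a conjugate of $c_1$ is a proper root of $d$, and this root does not lie in $B$. By Lemma \ref{lem:ports}(ii), $c_1$ is conjugate to a power of $y$. Therefore $r=\pm1$ and $|n|\geq2$.

After inverting some of these elements, and changing the signs of $n$ and $j$ accordingly, we may assume that $c_1$ is conjugate to $y$ and that $c_{i+1}$ is conjugate to $\sigma(c_i)$ in $H$. Elements of $F_0$ that are conjugate in $H$ have images differing by an integer multiple of $\bar w$. So $\bar d=t^k\bar y+t\beta\bar w$ for some $\beta\in\ZZ[t]$, that is,
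\begin{equation}\label{eq:alex}
(t^k-n)\bar y=(j-t\beta)\bar w.
\end{equation}
A monic common factor of $t^k-n$ and $j-t\beta$ has integer coefficients and constant term dividing both $n$ and $j$. Its roots lie outside the closed unit disc, so it is constant. Hence $t^k-n$ divides $\bar w$ in $\QQ[t^{\pm1}]$. Symmetrically, $z_A$ gives a divisor $t^{-k'}-n'$ of $\bar w$, with $k'\ge1$ and $|n'|\geq2$.

If $a$ is unbalanced, then by symmetry we may assume that $[a]=[y]$ in $G$. In $H_1(\ker\phi;\QQ)=\QQ[t^{\pm1}]/(\bar w)$, the element $\bar a=1$ is then a unit multiple of $\bar y$. By \eqref{eq:alex}, $\bar w$ divides $t^k-n$. This is impossible, as the roots of $t^{-k'}-n'$ lie inside the unit disc.
\end{proof}

\subsection{Exceptional intersections}

Let $C=\langle a_1,\dots,a_{N-1}\rangle$. We need two theorems about the subgroups $A$ and $B$ of $H$. The case $U=V$ of the first is due to Bagherzadeh \cite{Bagherzadeh}.

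\begin{thm}[Collins \cite{Collins}]
If $U,V\in\{A,B\}$ and $h\in H\smallsetminus UV$, then $U\cap hVh^{-1}$ is cyclic or trivial.
\end{thm}

\begin{thm}[Howie {\cite[Theorem C]{Howie}}]
Suppose that $A\cap B\neq C$ in $H$. Then there are $x\in A\smallsetminus C$ and $y\in B\smallsetminus C$ such that one of the following holds.
\begin{enumerate}[(1)]
\item The word $w$ is conjugate in $F_0$ into $\langle x,y\rangle$, and $x^m=y^n$ in $H$ for some $m,n\neq0$.
\item The word $w$ is conjugate in $F_0$ into $\langle xy,z\rangle$ for some $z\in C$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:exceptional}
In Case I, if there are two distinct ports and $A\cap B\neq C$, then $P$ has non-trivial centre.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the core graph of $K$. Suppose that $U$ is a component of $\Lambda_{a_N}$ and $V$ is a component of $\Lambda_{a_0}$, that neither is a tree, and that they meet. Then $\chi(U\cup V)=-\chi(U\cap V)\ge-1$. If their circles are distinct, it follows that $U\cap V$ is a tree and that
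\begin{equation}\label{eq:split}
K=\pi_1U*\pi_1V,\qquad\text{with both factors cyclic.}
\end{equation}
Suppose instead that their circles coincide. A port other than this circle is disjoint from one of $U,V$ and is not contained in the other. So $U\cup V\neq\Lambda$, and $\pi_1(U\cup V)$ is cyclic. Thus \eqref{eq:split} holds whenever $\pi_1(U\cup V)$ is not cyclic.

First suppose that $w$ is cyclically a word in $A$ followed by a word in $B$. These words lift to paths in components $U$ and $V$ with $U\cup V=\Lambda$. The loop $w$ crosses every edge of $\Lambda$ at least twice, including those labelled $a_0$ or $a_N$, so neither $U$ nor $V$ is a tree. Hence \eqref{eq:split} holds, and $w$ is conjugate to a product of a non-trivial element of each factor. The two generators of $P$ then have a common non-trivial power, which is central.

Now suppose that $w$ is not of this form, and let $K'$ be the subgroup given by Howie's theorem. Write a conjugate of $w$ as a cyclically reduced word in its two generators. In (1), this word contains at least two maximal powers of $x$. In (2), we have $z\neq1$, and the word contains at least two occurrences of $(xy)^{\pm1}$. No letter $a_0$ or $a_N$ cancels when the word is reduced in $F_0$, and each of these subwords crosses every $a_0$-edge of the core graph of $K'$. So this graph, with a 2-cell attached along $w$, is $a_0$-closed. By Lemma \ref{lem:Ke}, $K'$ is conjugate into $K$.

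In (1), the elements $x$ and $y$ lift to loops at a common vertex of the cover corresponding to $K$. Retracting to $\Lambda$, we obtain non-commuting loops in components $U$ and $V$. So \eqref{eq:split} holds, and $x^m=y^n$ again gives a central element. In (2), the same reasoning applies to $x^{-1}zx\in A$ and $yzy^{-1}\in B$. But these loops are conjugate in $K$, which contradicts \eqref{eq:split}.
\end{proof}

\section{Proof of the cluster theorem}

We keep the notation of Section \ref{sec:theta}. By Propositions \ref{prop:bridge} and \ref{prop:caseII}, each component of $\Theta$ has at most one embedded cycle. In Case I we assume throughout that Theorem \ref{thm:cluster} holds for $P$. The end vertex of a closed bridge is then balanced, since it is essential in $P$. So every component of $\Theta$ has at most one unbalanced vertex, and is covered by Lemma \ref{lem:theta}.

An unbalanced class of $G$ is \emph{new} if its component has a cycle. In Case I there is at most one new class, and it comes from a closed bridge with $p\neq p'$.

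\subsection{Hyperbolic elements}

Let $T$ be the Bass--Serre tree of the splitting. The edges at the vertex $H$ correspond to cosets $hA$ and $hB$. Call a pair of adjacent edges \emph{straight} if it is a translate of the pair $A,B$. By Collins' theorem, every other pair has cyclic pointwise stabilizer. A hyperbolic element is \emph{narrow} if its axis contains a pair of adjacent edges that is not straight.

A hyperbolic element $s$ is \emph{horizontal} if $\phi(s)=0$, and \emph{vertical} otherwise. The axis of a horizontal element changes direction, so horizontal elements are narrow. Up to conjugacy and inversion, a primitive element of $F$ is either $a$ or of the form $ta^{i_1}\cdots ta^{i_k}$ \cite{CMZ}. So primitive elements are never narrow.

For $g\neq1$ elliptic, let $T_g$ be the subtree of points fixed by some non-trivial power of $g$. It is invariant under $\Comm(g)$. So each elliptic element of $\Comm(g)$ fixes a vertex of $T_g$, and each hyperbolic element of $\Comm(g)$ has its axis in $T_g$. A \emph{support} of a hyperbolic element $s$ is a non-trivial elliptic element commensurated by a non-trivial power of $s$.

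\begin{lemma}\label{lem:narrow}
Any two supports of a narrow element are commensurable. A narrow stable letter is bare.
\end{lemma}

\begin{proof}
Any two supports have powers fixing a given pair of edges of the axis. This proves the first assertion. Suppose that a power of $s$ commensurates a hyperbolic element $g$ that is not commensurable with $s$. Then suitable powers of $s$ and $g$ generate a copy of $\ZZ^2$ acting by translations on their common axis. A generator of the kernel is a support that commutes with a power of $s$. If $s$ is also a stable letter, this contradicts the first assertion.
\end{proof}

\begin{lemma}\label{lem:newletters}
In Case I, if $P$ has trivial centre, then every stable letter of a new class is narrow.
\end{lemma}

\begin{proof}
Let $s$ be a stable letter of $g$, where $[g]$ is new. The vertices of $\Theta_g$ are balanced, so $s$ is hyperbolic. Taking the class of a power of $g$ in each vertex and edge stabilizer defines an $s$-invariant map $T_g\to\Theta_g$. If $s$ is not narrow, then its axis maps to a periodic directed path, which runs around the closed bridge.

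Consider the straight pair of edges at a vertex of the axis above the end vertex of the bridge. It gives an element of $A\cap B$ that is conjugate in $A$ to a non-trivial power of $p$, and in $B$ to a power of $p'$. By Lemma \ref{lem:exceptional} this element lies in $C$, so the two powers are conjugate in $F_0$. This is impossible, because $p,p'$ is a basis of the malnormal subgroup $K$.
\end{proof}

\subsection{Computing $\cN(G)$}

Let $\cN_0\subseteq\cN(G)$ be the full subgraph on the elliptic classes and the nodes $\partial g$. Commuting elliptic elements have a common fixed vertex, and an elliptic stable letter of $g$ fixes a vertex of $T_g$. So $\cN_0$ is obtained from $\cN(H)$ by identifying the classes in each component of $\Theta$, and then adding an isolated node $\partial g$ for each new class.

In Case II, $\cN_0$ therefore has no edges. In Case I, let $\bar\cN$ be $\cN(P)$, with $[p]$ and $[p']$ identified if there is a bridge. Then $\cN_0$ is the union of $\bar\cN$ and a set of isolated nodes, and every unbalanced class lies in $\bar\cN$.

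A node of $\cN_0$ is \emph{winding} if it is either a balanced class whose component of $\Theta$ has a cycle, or the node $\partial g$ of a new class.

\begin{lemma}\label{lem:attach}
Each component of $\cN(G)\smallsetminus\cN_0$ either consists of horizontal classes and is adjacent to at most one node of $\cN_0$, or consists of vertical classes and is adjacent only to winding nodes.
\end{lemma}

\begin{proof}
Adjacent hyperbolic classes have representatives that generate a copy of $\ZZ^2$, and this contains a non-trivial elliptic element $g$. Both classes are adjacent to $[g]$, and either both are horizontal or both are vertical. By Lemma \ref{lem:narrow}, a horizontal class is adjacent to at most one node of $\cN_0$. By Lemma \ref{lem:theta}, the nodes of $\cN_0$ adjacent to a vertical class are winding.
\end{proof}

\subsection{The induction}

A cluster is \emph{exposed} if it contains the image of a primitive element of $F$, and \emph{essential} if it contains an essential element. By Lemma \ref{lem:reduce}, Theorem \ref{thm:cluster} follows from the next statement.

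\begin{theorem}\label{thm:ranktwo}
If $F$ has rank two and $w$ is imprimitive, then (i)--(iii) of Theorem \ref{thm:cluster} hold, together with the following.
\begin{enumerate}
\item[(iv)] In the situation of (iii), the cluster $\cC'$ is not exposed.
\item[(v)] If an unbalanced cluster $\cC$ is exposed, then every arrow that ends at an essential cluster starts at $\cC$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the number of rank-two subgroups of $F$ that contain $w$ imprimitively. In Case I, $K$ is a proper subgroup of $F$, so the theorem holds for $P$. We first prove (i) and (ii), for which $\phi$ is arbitrary.

In Case II, an unbalanced class is not winding. By Lemma \ref{lem:attach}, the other nodes of its cluster are horizontal classes. So (i) holds by Lemma \ref{lem:theta}, and $\phi$ kills the cluster.

In Case I, the cluster in $P$ of one end of the bridge is essential, and hence balanced. So each component of $\bar\cN$ contains at most one class that is unbalanced in $G$. The only possible winding node of $\bar\cN$ is $[p]$, when the bridge is closed and has ratio one. Its component is then balanced. By Lemma \ref{lem:attach}, distinct components of $\bar\cN$ lie in distinct clusters, which we call \emph{old}. If a component has no winding node, then its cluster is obtained by adding horizontal classes. Again (i) holds by Lemma \ref{lem:theta}, and $\phi$ kills every unbalanced cluster. Since $\phi$ was arbitrary, (ii) follows.

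Now fix $\phi$. Under the hypothesis of (v), some primitive element is inessential, so $b_1(G)=1$. The essential elements are then exactly the vertical ones.

In Case II, no arrow ends at an unbalanced cluster, so (iii) and (iv) are vacuous. An exposed unbalanced cluster contains $[a]$, which is its only elliptic class. So (v) follows from Proposition \ref{prop:caseII}.

For the rest of the proof we are in Case I. We claim that an exposed old cluster contains a port. This is clear if it contains the winding node $[p]$. Otherwise it consists of nodes of $\bar\cN$ and horizontal classes, so it contains $[a]$, and $[a]\in\bar\cN$. The component $\Theta_a$ then has a peripheral vertex. It also has the edge $a_0$, so some peripheral vertex in it meets an edge. This proves the claim.

For (v), suppose that some arrow ends at an essential cluster. That cluster contains a winding node, and either the arrow is new or the cluster is old. In both cases the bridge is closed. If its ratio is not one, then no old cluster is essential, so the arrow is that of the new class $[p]$. Both ports lie in $[p]$, so $\cC$ is the cluster of $[p]$ by the claim. If the ratio is one, then $\bar\cN=\cN(P)$, there is no new class, and the arrow ends at the cluster of $[p]$. This cluster is essential in $P$, and $\cC$ is exposed in $P$ by the claim. So (v) for $P$ applies.

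For (iii) and (iv), let $\alpha$ be the arrow from $\cC$ to $\cC'$, and let $\beta\neq\alpha$ end at $\cC$. If there is a new class, then $\bar\cN$ has no winding node, so the arrow of the new class does not end at an old cluster. Hence $\beta$ comes from $P$.

Suppose that $\alpha$ is the arrow of the new class $[p]$. The group $P$ has an unbalanced element, so $\cN(P)$ is disconnected by (ii), and therefore $P$ has trivial centre. By Lemmas \ref{lem:newletters} and \ref{lem:narrow}, the stable letters of $p$ are narrow and bare. Their classes are adjacent only to $\partial p$, so they are the only classes in $\cC'$. They are hyperbolic, and hence balanced, and they contain no primitive element.

Suppose instead that $\alpha$ comes from $P$. In $\cN(P)$, the arrow $\beta$ ends at the cluster where $\alpha$ starts. Otherwise these two clusters would be those of the two ends of the bridge. The one where $\alpha$ starts would be unbalanced and exposed, and the other would be essential, contradicting (v) and (i) for $P$. By induction, $\alpha$ ends at a cluster $\cC_P'$ of $P$ that is balanced, is not exposed, and consists of bare elements.

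In particular, $\cC'_P$ contains no port. So $\cC'$ is obtained from it by adding horizontal classes, is balanced, and is not exposed. Let $s\in P$ lie in $\cC'_P$. No non-trivial power of $s$ fixes an edge of $T$. So an element commensurated by such a power is elliptic and has a power in $H$. Hence $s$ is bare in $G$, by Lemma \ref{lem:reduce}. It also follows that the horizontal classes of $\cC'$ are attached at nodes of the form $\partial g$. Their elements are therefore bare, by Lemma \ref{lem:narrow}.
\end{proof}

\section{Dehn functions}

Free groups and one-relator groups with torsion are hyperbolic. So let $G=F/\ncl w$ be torsion-free and not free, with $F$ of any finite rank. For $g$ unbalanced, the \emph{modulus} of $g$ is the generator $q>1$ of the image of $\Delta_g$.

Let $\cW(g)$ be the smallest union of classes that contains $g$ and has the following property: if it contains two non-commensurable elements of a subgroup isomorphic to $\ZZ^2$, then it contains all the non-trivial elements of that subgroup. We say that $g$ is \emph{self-distorting} if it has integer modulus and has a stable letter in $\cW(g)$. We prove Theorem \ref{thm:gap} in the following more precise form.

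\begin{theorem}\label{thm:precise}
If $G$ has a self-distorting element, then Theorem \ref{thm:gap}(ii) holds. Otherwise Theorem \ref{thm:gap}(i) holds.
\end{theorem}

\subsection{The lower bound}

\begin{lemma}\label{lem:cramer}
Let $g$ and $u$ be words, with $g\neq1$ and $u=g^x$ in $G$. Then
\[
|x|\le|u|\cdot|w|^{\delta(2|u|+2|g|)}.
\]
\end{lemma}

\begin{proof}
Let $X'$ be the cover of $X$ corresponding to $\langle g\rangle$. By asphericity, $H_2(X')=0$. A minimal diagram for $[u,g]$ gives a map from a torus to $X'$. Its image lies in a subcomplex $Y$ with at most $\delta(2|u|+2|g|)$ faces, and $H_2(Y)=0$. If $u$ and $g$ were independent in $H_1(Y;\QQ)$, then some cup product would be non-zero on the torus. So they are dependent. Comparing with $H_1(X')$, we get an equation of rational 1-chains
\[
u=xg+\sum_f\beta_f\,\partial f,
\]
where $f$ runs over the faces of $Y$. The integer vectors $g$ and $\partial f$ are linearly independent. The bound follows from Cramer's rule and Hadamard's inequality.
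\end{proof}

Suppose that $g$ is self-distorting, and write $\ell$ for word length in $G$. Consider the elements $k\neq1$ for which there are integers $M,L\geq1$ with $\ell(k^{Mx})\le L\ell(g^x)+L$ for all $x$. They form a union of classes with the closure property that defines $\cW(g)$, so they include a stable letter $s$ of $g$.

After inverting $s$ if necessary, $sg^ms^{-1}=g^{\pm mQ}$ for integers $m\ge1$ and $Q\ge2$. Conjugating $g^m$ by $s^{Mx}$ gives
\[
\ell\big(g^{mQ^{Mx}}\big)\le L'\ell(g^x)+L'\qquad(x\geq1)
\]
for some constant $L'$. Iterating, we find exponents $x_k\ge\tow(k)$ with $\ell(g^{x_k})\le2^{O(k)}$. Lemma \ref{lem:cramer} now gives the first assertion of Theorem \ref{thm:precise}.

\subsection{Heights}

From now on, $G$ has no self-distorting element.

\begin{lemma}\label{lem:height}
There is a function $h\colon G\smallsetminus1\to\{0,1,2\}$ with the following properties.
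\begin{enumerate}[(i)]
\item It is constant on classes, and elements of height zero are balanced and bare.
\item On each subgroup isomorphic to $\ZZ^2$ it is constant, except that it may be larger on one maximal cyclic subgroup.
\item The stable letters of an unbalanced element $g$ all have the same height. Either this height is less than $h(g)$, or $h(g)=2$ and the modulus of $g$ is not an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a balanced cluster height $0$ if all its elements are bare, and height $1$ otherwise. Let $\cC$ be the cluster of an unbalanced class $[g]$, and let its arrow end at $\cC'$.

If $\cC'$ is balanced, put $h(\cC)=h(\cC')+1$. If $\cC'\neq\cC$ is unbalanced, then by Theorem \ref{thm:cluster}(iii) the arrow from $\cC'$ ends at a cluster of height $0$. So $h(\cC')=1$, and we put $h(\cC)=2$. Finally, suppose that $\cC'=\cC$. If the modulus of $g$ is not an integer, put $h(\cC)=2$. If it is an integer, put $h=2$ on $\cW(g)$ and $h=1$ on the rest of $\cC$. The stable letters of $g$ then have height $1$, because $g$ is not self-distorting.
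\end{proof}

If $h(s)=0$ and $s^n$ is a stable letter of $g$, put $\|s\|=|\log\Delta_g(s^n)|/|n|$. Since $s$ is bare, this number is well defined. It is invariant under conjugation, and $\|s^x\|=|x|\,\|s\|$.

A \emph{syllable} is a formal power $g^x$ with $g\neq1$. If $h(g)=0$, it has \emph{weight} $|x|\,\|g\|$ and \emph{size} zero. Otherwise it has weight zero, and its size is the least integer $R\ge0$ with $|x|\le E_{h(g)}(R)$. For a finite set $\Xi\subseteq G\smallsetminus1$, a \emph{$\Xi$-word of type $(n,\omega,R)$} is a product of at most $n$ syllables with bases in $\Xi$, of total weight at most $\omega$, and each of size at most $R$.

An \emph{adapted pair} is a basis $b,c$ of a subgroup $Z\cong\ZZ^2$ such that $h$ attains its maximum on $Z$ at $b$. Every such subgroup has an adapted pair. The \emph{size} of $b^xc^y\in Z$ is the larger of the sizes of its two syllables.

\begin{remark}\label{rem:sizes}
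If $j\neq0$, then $h(b^ic^j)=h(c)\le h(b)$. So, for fixed $g\in Z\smallsetminus1$, the size of the syllable $g^x$ differs by $O(1)$ from its size as an element of $Z$. Likewise, passing to another adapted pair of a finite-index subgroup, or conjugating by a fixed element, changes sizes by $O(1)$. A product of $n$ elements of $Z$ of size at most $R$ has size at most $R+O(n)$.

We may also replace the elements of $\Xi$ by fixed conjugates, powers or roots, at the cost of boundedly many extra letters for each syllable. This changes the type of a word to $(O(n),\omega+O(n),R+O(1))$.
\end{remark}

\begin{definition}
A subgroup $D\le G$ is \emph{controlled} if, for every finite $\Xi\subseteq D\smallsetminus1$ and every \emph{target}, meaning a non-trivial element $c$ or an adapted pair $b,c$ in $D$, there is a polynomial $f$ with the following property. If a $\Xi$-word of type $(n,\omega,R)$ represents $c^x$, respectively $b^xc^y$, then this latter word has weight at most $\omega+f(n)$ and size at most $R+f(n+\omega)$.
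\end{definition}

It is important that $\omega$ and $R$ appear with coefficient one in their respective bounds. This allows the estimate to be applied polynomially many times in succession.

\subsection{Generalized Baumslag--Solitar groups}

A \emph{generalized Baumslag--Solitar (GBS) group} is the fundamental group of a finite graph of infinite cyclic groups. The next lemma is a gap estimate of the kind familiar for lacunary polynomials. It explains why only integer moduli produce towers.

\begin{lemma}\label{lem:sparse}
Let $q=u/v$ in lowest terms, with $u>v>1$. There is a constant $L$ with the following property. If $x=\sum_{i=1}^m\mu_iq^{e_i}$ is an integer, where $\mu_i,e_i\in\ZZ$, and if $\mu\ge\max(2,\sum|\mu_i|)$, then $|x|\le\mu^{L^m}$.
\end{lemma}

\begin{proof}
We may assume that $e_1>\dots>e_m$. Suppose that exactly the first $k$ exponents are positive. For $j\le k$, put $e_j'=e_{j+1}$ if $j<k$ and $e'_k=0$, and let
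\[
y_j=\sum_{i\le j}\mu_iq^{e_i-e_j},\qquad z_j=q^{e_j-e_j'}y_j=q^{-e_j'}x-\sum_{i>j}\mu_iq^{e_i-e_j'}.
\]
The two expressions for $z_j$ show that $z_j\in\ZZ[1/v]\cap\ZZ[1/u]=\ZZ$. So $y_1=\mu_1$ and $y_{j+1}=z_j+\mu_{j+1}$ are integers, and $v^{e_j-e_j'}$ divides $y_j$. Hence $|z_j|\le|y_j|^{\log u/\log v}$. Since $|x-z_k|\le\mu$, where $z_0=0$, the lemma follows by induction on $j$.
\end{proof}

\begin{proposition}\label{prop:gbs}
Every GBS subgroup $V\le G$ is controlled.
\end{proposition}

\begin{proof}
This is clear if $V$ is cyclic. Otherwise let $g$ generate a vertex group, and write $\Delta=\Delta_g$, which is defined on all of $V$. Either $g$ is unbalanced or it lies, up to a power, in a copy of $\ZZ^2$, so $h(g)\ge1$. Let $W$ be the given word.

If the target $c$ is a stable letter of $g$, then $|\log\Delta(c^x)|$ is at most the sum of $|\log\Delta|$ over the syllables of $W$. Only the stable letters contribute, and they all have height $h(c)$. This gives the required bound. For the other targets we proceed in three steps.

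\emph{Step 1: flat lines.} Call a line in the Bass--Serre tree of $V$ \emph{flat} if it is the axis of an element with $\Delta=1$. The square of such an element commutes with a power of $g$. So the stabilizer of a flat line is virtually $\ZZ^2$, and is therefore $\ZZ^2$ or the Klein bottle group. We call its maximal $\ZZ^2$ subgroup, which has index at most two, the \emph{torus} of the line. Every $\ZZ^2$ subgroup of $V$ lies in a torus.

Consider finitely many orbits of axes. We claim that a flat line among them has bounded overlap with each of the others. There is an $M$ such that the elliptic subgroup of its torus has index dividing $M$ in each vertex stabilizer along the line. If the overlap with the axis of a stable letter $s$ contains vertices $v$ and $s^iv$, it follows that $M^{-1}\le\Delta(s)^i\le M$, which bounds $i$.

For two flat lines, choose elements $k,k'$ of their tori that translate along the overlap in the same direction, by the same bounded distance. If the overlap is long, then the elements $k^{-i}k'^i$ with $0\le i\le M$ all fix one vertex of it. Two of them are congruent modulo the subgroup of index $M$ in the stabilizer of that vertex, and this subgroup lies in both tori. So a power of $k$ lies in the torus of $k'$, and the lines are equal. This proves the claim.

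\emph{Step 2: removing flat syllables.} Choose one flat line in each orbit that arises from $\Xi$ or from the target. By Remark \ref{rem:sizes}, we may write $W$ as a product of letters, elliptic syllables, powers of stable letters, and elements of the tori of the chosen lines. We may also assume that the target is elliptic or lies in one of these tori. In the second case, let $\zeta$ be the value of $W$ and put $\zeta^{-1}$ at the front of the word.

The word now traces a closed path in the tree. Each torus factor runs along a translate of its line, after a bounded initial path and before a bounded final path. If two factors run along the same translate, then the subword between them stabilizes the chosen line. So we may move the later factor to the left and merge it with the earlier one. This changes the later factor at most by a fixed involution of the torus. Repeat until all the torus factors run along distinct lines. They then have size at most $R+O(n)$, except that the first factor, in the second case, is $\zeta^{-1}\zeta'$ with $\zeta'$ of this size.

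The segment traced by each torus factor is covered by the rest of the closed path. By Step 1, it has length $O(n)$. So each torus factor is the product of one elliptic syllable and $O(n)$ letters. By Remark \ref{rem:sizes}, the elliptic syllable has size at most $R+O(n)$ whenever the factor does. Conversely, a bound on the elliptic syllable of $\zeta^{-1}\zeta'$ gives one on $\zeta$.

It therefore suffices to treat an elliptic target $c$ and a word $W$ made of $m=O(n^2)$ letters, elliptic syllables and powers of stable letters. Its weight is at most $\omega'=\omega+O(m)$, and its sizes are at most $R'=R+O(n)$.

\emph{Step 3: the affine representation.} There is a homomorphism from $V$ to the affine group of $\QQ$ that sends non-trivial elliptic elements to non-trivial translations, and whose linear part is $\pm\Delta$. A stable letter acts with a fixed point, so the translation part of any of its powers is a sum of two terms, each a constant times a power of the modulus $q$ of $g$. Evaluating $W=c^x$ and clearing a fixed denominator, we find that a fixed non-zero integer multiple of $x$ equals
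\[
\sum_i\mu_iq^{e_i},\qquad\mu_i\in\ZZ,\quad|\mu_i|\le O(E_{h(g)}(R')),
\]
with $O(m)$ terms. Each $|e_i|$ is at most a constant times the sum of the absolute values of the exponents of the stable letters in $W$.

If $V$ has no stable letters, then every $e_i$ is zero. If they have height zero, then $|e_i|=O(\omega')$. If they have height one and $h(g)=2$, then $|e_i|=O(m2^{R'})$. In each of these cases,
\[
|x|\le E_{h(g)}(R'+O(m+\omega')).
\]
By Lemma \ref{lem:height}(iii), in the remaining case $h(g)=2$ and $q\notin\ZZ$. The same bound then follows from Lemma \ref{lem:sparse}, because $E_2(R'+r)=E_2(R')^{2^r}$.
\end{proof}

\subsection{Hierarchies and the upper bound}\label{ss:hierarchies}

A graph of groups is \emph{acylindrical} if all sufficiently long segments of its Bass--Serre tree have trivial pointwise stabilizer. Let $\mathcal H$ be the smallest class of groups that contains the GBS groups and is closed under forming finite acylindrical graphs of groups whose edge groups are $\ZZ$, $\ZZ^2$ or the Klein bottle group.

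\begin{thm}[Kharlampovich--Miasnikov]
Every finitely generated torsion-free one-relator group is hyperbolic relative to finitely many subgroups that belong to $\mathcal H$.
\end{thm}

The relative hyperbolicity is \cite[Theorem A]{KM1}. The decomposition of the peripheral subgroups is given by \cite[Proposition 2.2]{KM1} together with \cite[Theorem 3.1, Proposition 4.1, Theorem 4.1 and \S5]{KM2}. For acylindricity, see Lemma 3.2 and the proof of Theorem 4.1 in \cite{KM2}.

\begin{proposition}\label{prop:controlled}
Every subgroup $D\le G$ that belongs to $\mathcal H$ is controlled.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:gbs} and induction, we may assume that $D$ has an acylindrical splitting as above, with controlled vertex groups. The stabilizer of an axis is then infinite cyclic, and adapted pairs are elliptic. Distinct axes from finitely many orbits have bounded overlap, since otherwise the commutator of their generators would fix a long segment.

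By Remark \ref{rem:sizes}, we may assume that the hyperbolic elements of $\Xi$ generate the stabilizers of their axes, that these axes lie in distinct orbits, and that a hyperbolic target belongs to $\Xi$. If the target $c$ is hyperbolic, put $c^{-x}$ at the front of the word. As in Step 2 above, merge hyperbolic syllables that run along the same line, always moving the later one to the left. Afterwards every hyperbolic exponent is $O(n)$. For a hyperbolic target, this shows that $x$ differs by $O(n)$ from a sum of exponents of $c$ in the original word, as required.

For an elliptic target, expand the hyperbolic syllables into letters. We obtain a loop in the graph of groups with $m=O(n^2)$ edges and vertex syllables. It has weight at most $\omega+O(m)$ and sizes at most $R+O(1)$, and we may base it at a vertex whose group contains the target. Write each element of an edge group either as a power of a generator, or as $b^xc^y$ times a coset representative, for a fixed adapted pair.

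A Britton reduction replaces a word in a vertex group by an element of an edge group, in this form. There are $O(m)$ reductions, and the number of syllables remains $O(m)$. Since the vertex groups are controlled, each reduction adds at most a polynomial in $m$ to the total weight. It therefore adds at most a polynomial in $m+\omega$ to the largest size. We end with a word in the base vertex group, and one more application of the inductive hypothesis completes the proof.
\end{proof}

\begin{proposition}\label{prop:area}
Let $D\le G$ belong to $\mathcal H$, and fix a finite presentation of $D$ whose generators include $\Xi$. There is a polynomial $f$ such that every $\Xi$-word of type $(n,\omega,R)$ that is trivial in $D$ has area at most $E_2(f(n+\omega+R))$.
\end{proposition}

\begin{proof}
Call a quantity \emph{moderate} if it has a bound of this form. The length of the word is moderate, and sums and products of two moderate quantities are moderate. So the proposition holds for $D=\ZZ$. We use induction up the hierarchy, regarding a GBS group as a graph of cyclic groups.

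Write each element of $\Xi$ as a conjugate of a vertex element or of a cyclically reduced loop. Rewriting the word accordingly has moderate cost. The result traces a closed path in the Bass--Serre tree that has moderate length and consists of $O(n)$ geodesic segments. In particular, it visits each vertex $O(n)$ times.

Consider an excursion of the path beyond an edge, away from the base vertex. It is a subword of type $(O(n),\omega+O(n),R+O(1))$ over a fixed finite set, and it represents an element of an edge group. By Proposition \ref{prop:controlled}, this element is a product of at most three syllables whose weights and sizes are polynomial in $n+\omega+R$.

Replace the excursions by these elements, starting with the innermost ones. Each replacement uses one relation in a vertex group, with $O(n)$ syllables of polynomial weight and size. By induction, this relation has moderate area. Moving the resulting element across the edge also has moderate cost. The number of excursions is moderate, and what remains is one more relation of the same kind at the base vertex.
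\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:precise} and \ref{thm:gap}]
The lower bound was proved after Lemma \ref{lem:cramer}. Suppose that there is no self-distorting element. An ordinary word of length $n$ has type $(n,O(n),0)$. By Proposition \ref{prop:area}, the peripheral subgroups in the theorem of Kharlampovich and Miasnikov have Dehn functions at most $E_2(f(n))$, for some polynomial $f$.

By the linear relative isoperimetric inequality, a relation of length $n$ in $G$ has a diagram with $O(n)$ ordinary cells and with peripheral cells of total perimeter $O(n)$ \cite[Chapter 2]{Osin}. So $\delta(n)\le O(n)\cdot E_2(f(O(n)))$, which is at most $E_2(n^c)$ for some $c$ and all large $n$.
\end{proof}

\begin{thebibliography}{MUW11}

\bibitem[Bag76]{Bagherzadeh} G.~H. Bagherzadeh, \emph{Commutativity in one-relator groups}, J. London Math. Soc. (2) \textbf{13} (1976).

\bibitem[Ber94]{Bernasconi} A.~A. Bernasconi, \emph{On HNN-extensions and the complexity of the word problem for one-relator groups}, Ph.D. thesis, University of Utah, 1994.

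\bibitem[CMZ81]{CMZ} M.~Cohen, W.~Metzler and A.~Zimmermann, \emph{What does a basis of $F(a,b)$ look like?}, Math. Ann. \textbf{257} (1981).

\bibitem[Col08]{Collins} D.~J. Collins, \emph{Intersections of conjugates of Magnus subgroups of one-relator groups}, The Zieschang Gedenkschrift, Geom. Topol. Monogr. \textbf{14} (2008).

\bibitem[GW19]{GW} G.~Gardam and D.~J. Woodhouse, \emph{The geometry of one-relator groups satisfying a polynomial isoperimetric inequality}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem[Ger92]{Gersten} S.~M. Gersten, \emph{Dehn functions and $l_1$-norms of finite presentations}, Algorithms and classification in combinatorial group theory, MSRI Publ. \textbf{23}, Springer, 1992.

\bibitem[How05]{Howie} J.~Howie, \emph{Magnus intersections in one-relator products}, Michigan Math. J. \textbf{53} (2005).

\bibitem[KM26a]{KM1} O.~Kharlampovich and A.~Miasnikov, \emph{Relative hyperbolicity of one-relator groups and their Baumslag--Solitar subgroups}, arXiv:2612.24512.

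\bibitem[KM26b]{KM2} O.~Kharlampovich and A.~Miasnikov, \emph{The isomorphism problem for one-relator groups}, arXiv:2612.38287.

\bibitem[Lin22]{Linton} M.~Linton, \emph{Hyperbolic one-relator groups}, arXiv:2211.04371.

\bibitem[LW22]{LW} L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022); arXiv:1803.02671.

\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[MUW11]{MUW} A.~Myasnikov, A.~Ushakov and D.~W. Won, \emph{The word problem in the Baumslag group with a non-elementary Dehn function is polynomial time decidable}, J. Algebra \textbf{345} (2011).

\bibitem[OAI26]{OAI} OpenAI, \emph{Baumslag--Solitar-free one-relator groups are hyperbolic}, preprint, 2026, github.com/openai/math.

\bibitem[Osi06]{Osin} D.~V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

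\bibitem[Pla04]{Platonov} A.~N. Platonov, \emph{An isoperimetric function of the Baumslag--Gersten group}, Moscow Univ. Math. Bull. \textbf{59} (2004).

\bibitem[Tak51]{Takahasi} M.~Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. \textbf{3} (1951).

\end{thebibliography}

\end{document}
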